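\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\lr}[1]{\left\langle #1 \right\rangle}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\matrice}[1]{\left[\begin{matrix} #1 \end{matrix}\right]}

\title[Magnetic localization and confinement in dimension three]{Pure point spectrum and confinement for three-dimensional magnetic Dirac operators}
\author{Claude}
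\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a magnetic field alone can make the entire spectrum of the Weyl operator on $\R^3$ pure point. The field may decay at any rate slower than $|x|^{-1}$, which is optimal, or it may be stationary, mixing and arbitrarily weak. The same fields localize the Schr\"odinger, Pauli and massive Dirac operators. We also prove that every open subset of $\R^3$ carries a field that confines Dirac particles, and that no lower bound on the field strength guarantees confinement. The constructions treat field lines as curved interfaces of planar Dirac operators.
\end{abstract}

\maketitle

\section{Introduction}

A magnetic field bends the path of a charged particle, but exerts no force along its own lines. In the plane there is no such free direction, and Miller and Simon \cite{MS80} discovered that a field decaying more slowly than $|x|^{-1}$ can turn the whole spectrum of the Schr\"odinger operator into dense point spectrum. In space, particles slide along field lines. Massless particles of spin $1/2$ are the hardest to stop, because each line carries a mode that moves one way only and has no partner to be reflected into.

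This raises two questions which, to our knowledge, have remained open. Does the Miller--Simon phenomenon occur in dimension three? And does the one-way mode force continuous spectrum for massless particles in every bounded stationary field? We prove that the answers are yes and no, respectively. Our model is the Weyl operator
\begin{equation}\label{eq:H}
H = \sigma \cdot \Pi, \qquad \Pi = -i\nabla - A, \qquad \text{on } L^2(\R^3,\C^2),
\end{equation}
where $A$ is a smooth real vector potential with field $B = \operatorname{curl} A$. We treat at the same time the Schr\"odinger and Pauli operators, and write $L$ for either one:
\begin{equation}\label{eq:L}
L = \Pi^2 \ \text{ on } L^2(\R^3,\C), \qquad \text{or} \qquad L = H^2 = \Pi^2 - \sigma\cdot B \ \text{ on } L^2(\R^3,\C^2).
\end{equation}
These operators are essentially self-adjoint on $C_c^\infty(\R^3)$. The Dirac operator of mass $M$ squares to two copies of $H^2+M^2$, so our statements on spectral type carry over to it.

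Our starting point is the work of Bal, Becker, Drouot, Fermanian Kammerer, Lu and Watson \cite{BBD} on planar Dirac operators whose mass vanishes along a curve. It shows that the one-way wave follows the curve wherever the curve leads. We therefore make no attempt to reflect this wave, and lead it around closed loops instead.

\subsection{Simplified main results}
The two statements below are special cases of Theorem \ref{thm:3}. The first concerns decaying fields.

\begin{theo}\label{thm:1}
Let $b : [0,\infty) \to [1,\infty)$ be nondecreasing, with limit $b_\infty \in [1,\infty]$. There is a smooth vector potential whose field satisfies
\begin{equation}\label{eq:decay}
|\p^\alpha B(x)| \leq C_\alpha\, b(|x|) \lr{x}^{-1-|\alpha|},
\end{equation}
with $C_\alpha$ independent of $b$, and such that:
\begin{itemize}
\item $H$ has spectrum $\R$, which is pure point in $(-b_\infty,b_\infty)$;
\item $L$ has spectrum $[0,\infty)$, which is pure point in $[0,b_\infty^2)$.
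\end{itemize}
Each eigenfunction with a nonzero eigenvalue in these intervals satisfies $\|\psi\|_{L^2(|x| \geq X)} \leq Ce^{-cX}$ for some $C,c>0$.
\end{theo}

For instance, all energies can be localized by a field of size $\lr{x}^{-1}\log\log(20+|x|)$. The decay rate cannot be improved. If $\beta=\limsup |x||B(x)|$ is finite, then $\Pi^2$ has no eigenvalue above $\beta^2$ \cite{AHK23}; the case $\beta=0$ goes back to \cite{IU71}, and \cite{HK24} gives analogous thresholds for Pauli and Dirac operators. The planar examples of \cite{MS80}, see also \cite[Chapter 7]{Th92}, show that such thresholds are needed in dimension two. Theorem \ref{thm:1} shows that they are needed in dimension three, and are of the right order.

The second statement concerns random fields.

\begin{theo}\label{thm:2}
Let $\eps>0$ and $N \in \N$. There is a smooth random vector potential on $\R^3$, stationary and mixing under translations, such that almost surely:
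\begin{itemize}
\item $\|B\|_{C^N(\R^3)} \leq \eps$;
\item $H$ and $L$ have spectra $\R$ and $[0,\infty)$, and these spectra are pure point.
\end{itemize}
Each eigenfunction with a nonzero eigenvalue satisfies $\|\psi\|_{L^2(|x|\geq X)} = O(X^{-k})$ for all $k$.
\end{theo}

\subsection{Physical motivations}
The operator \eqref{eq:H} describes chiral fermions, and electrons near a single node of a Weyl semimetal. Holding such particles in place is delicate, since the Klein effect makes electrostatic barriers transparent. Magnetic fields are the natural alternative.

On an open set $\Omega$, one says that a field \emph{confines} when the Hamiltonian is essentially self-adjoint on $C_c^\infty(\Omega)$, so that particles never feel the boundary. For Schr\"odinger operators, Colin de Verdi\`ere and Truc \cite{CT10} obtained confinement in any dimension from fields that grow like the inverse square of the distance to $\p\Omega$, under a condition on their direction. Nenciu, Nenciu and Obermeyer \cite{NNO21} proved a criterion of the same type for planar Dirac operators. Their argument relies on two-dimensional supersymmetry, and leaves open whether a magnetic field can confine Dirac particles in space. Theorem \ref{thm:4} settles this: confinement is possible in every open set, but no criterion based on a lower bound for $|B|$ can hold.

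\subsection{Topological indices and spectral type}
The one-dimensional analogue of \eqref{eq:H} is $-i\p_x - A(x)$. It models the edge of a quantum Hall sample, and its spectrum is absolutely continuous for every $A$. Absolutely continuous spectrum also survives in realistic models of such edges \cite{FGW00,BW22}.

The Weyl operator is the next member of this family: it models the boundary of a four-dimensional Hall insulator \cite{ZH01}. That such boundaries evade Anderson localization is a guiding principle in the classification of topological phases \cite{SRFL08}. Its rigorous form, for lattice models, is that a nonzero boundary index is incompatible with fractional moment bounds on the resolvent \cite{PS16}. This does not determine the spectral type.

Theorem \ref{thm:2} shows that, for the Weyl operator, the protection does not extend to the spectral type. We stress two limitations:
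\begin{itemize}
\item our eigenfunctions do not decay uniformly, and we make no claim of dynamical localization;
\item our fields have structure at arbitrarily large scales, and we make no claim about disorder with a finite range of dependence.
\end{itemize}

\subsection{Connection with edge states}
The operator studied in \cite{BBD} is a planar Dirac operator with a mass $\kappa$ that changes sign across a curve $\Gamma$. In the semiclassical regime it is an insulator away from $\Gamma$. Along $\Gamma$ it carries one-way wavepackets, which are built from the Gaussian zero mode of a straight interface by solving transport equations. See \cite{Dr26,FV26} for recent work on corners and on multiple or singular interfaces.

Suppose that $A = \Psi(\rho,z)\,d\te$ in cylindrical coordinates. In the sector of angular momentum $m$, the Weyl operator is exactly such a planar operator, with
\begin{equation}\label{eq:kappa}
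\kappa_m = \frac{m-\Psi}{\rho}, \qquad \Gamma_m = \{\Psi = m\}.
\end{equation}
The interfaces $\Gamma_m$ are the magnetic field lines. This dictionary suggests two things.
\begin{itemize}
\item[(i)] \emph{Closed interfaces trap.} We build toroidal shells, called walls, in which every $\Gamma_m$ is a union of closed curves. A wall has no spectral gap, since it is full of circulating edge states. Yet each sector contains an insulating layer that runs all the way around the wall. The position of this layer depends on $m$.
\item[(ii)] \emph{Open interfaces leak.} If an interface reaches $\p\Omega$, its edge state escapes, no matter how strong the field is.
\end{itemize}
Point (i) uses the insulating half of the picture in \cite{BBD} and leads to Theorems \ref{thm:1}--\ref{thm:3}. Point (ii) uses the wavepacket of \cite{BBD} and its first corrector, and leads to Theorem \ref{thm:4}(b).

The planar examples of \cite{MS80} rely on a global rotational symmetry. In space this is of little help: $\Psi$ vanishes on the axis, so if $\Psi$ is large away from it then the interfaces run to infinity along it. We use the symmetry only inside each wall, and give each wall its own axis.

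Several other ingredients are borrowed. Trapping by conservation of angular momentum is the classical principle behind the tokamak, and the role of field lines for low-energy spinors is central in \cite{ES04}. Exhausting $\R^3$ by nested tori comes from \cite{JY69}. Sparse barriers were used to remove absolutely continuous spectrum in \cite{SS89}, and the exclusion of double resonances is the method of \cite{FMSS85,DK89}. Averaging over dilations appears in \cite{CHM96}. The staggered plates of \S\ref{sec:4.1} imitate the labyrinths of \cite{JX80}.

\subsection{Organization of the paper}
\begin{itemize}
\item In \S\ref{sec:2} we derive \eqref{eq:kappa}, define walls, and show that they decouple their two sides up to exponentially small errors.
\item In \S\ref{sec:3} we prove localization for nested walls, and deduce Theorems \ref{thm:1} and \ref{thm:2}.
\item In \S\ref{sec:4} we study confinement.
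\end{itemize}

\subsection*{Notations}
\begin{itemize}
\item $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices, $D_x=-i\p_x$ and $\lr{x} = (1+|x|^2)^{1/2}$.
\item We identify vector fields with $1$-forms. Unlabelled norms are $L^2$ norms, and scalar products are antilinear in the first slot.
\item $\mathbb{B}(c,r)$ is the closed ball of center $c$ and radius $r$.
\item A \emph{dilation} of ratio $s>0$ is a map $x \mapsto a+sx$. It acts on potentials by push-forward of $1$-forms.
\item If $O \subset \R^3$ is bounded and open, $L_O$ is the Dirichlet realization of $L$ on $O$.
\end{itemize}

\section{Interfaces and walls for axisymmetric fields}\label{sec:2}

Let $(\rho,\te,z)$ be cylindrical coordinates about a vertical axis, and $A = \Psi(\rho,z)\,d\te$. The field is tangent to the level curves of $\Psi$ in each meridian half-plane, and $|B| = |\nabla \Psi|/\rho$.

\subsection{Reduction to planar domain walls}
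For $m \in \Z+1/2$, define an isometry from $L^2(d\rho\,dz)$ to $L^2(dx)$ by
\[
\UU_m u = (2\pi\rho)^{-1/2}\, e^{im\te} e^{-i\te\sigma_3/2}\, u(\rho,z).
\]
Its range is the eigenspace of $D_\te+\sigma_3/2$ for the eigenvalue $m$.

\begin{lemm}\label{lem:red}
In $\{\rho>0\}$ we have $H\,\UU_m = \UU_m h_m$, where
\begin{equation}\label{eq:hm}
h_m = \sigma_1 D_\rho + \sigma_3 D_z + \kappa_m \sigma_2, \qquad \kappa_m = (m-\Psi)/\rho.
\end{equation}
\end{lemm}

\begin{proof}
With $V=e^{-i\te\sigma_3/2}$, we have
\[
H = V\sigma_1V^{-1} D_\rho + V\sigma_2V^{-1}\rho^{-1}(D_\te-\Psi) + \sigma_3D_z.
\]
Moving $\UU_m$ to the left replaces $D_\rho$ by $D_\rho + i/(2\rho)$, and $D_\te$ by $m-\sigma_3/2$. The two extra terms cancel because $\sigma_2\sigma_3 = i\sigma_1$.
\end{proof}

After a permutation of the Pauli matrices, \eqref{eq:hm} is the Hamiltonian of \cite{BBD}.

\subsection{Walls}
Fix once and for all $p \in C_c^\infty\big((1/2,1)\big)$, real and equal to $1$ on $[5/8,7/8]$. A \emph{wall} $W$ is specified by a center $c\in\R^3$, a radius $R$, a thickness $w$ and a height $b$, with
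\[
1 \leq w \leq R/2, \qquad bR \geq 1.
\]
Use cylindrical coordinates centered at $c$. The \emph{core} of $W$ is the circle $\{\rho=2R,\ z=0\}$. Let $t$ be the distance to the core, and set
\[
T = \{t<R\}, \qquad S = \{R \leq t \leq R+w\}, \qquad U = \{t<R+w\}.
\]
We call $S$ the \emph{shell}. It separates the solid torus $T$ from infinity. On $S$ we have $R/2 \leq \rho \leq 7R/2$, and $\overline U \subset \mathbb{B}(c,7R/2)$. The potential of the wall is
\begin{equation}\label{eq:AW}
A_W = \Phi\, p(\tau)\, d\te, \qquad \tau = \frac{t-R}{w}, \qquad \Phi = 8bR.
\end{equation}
It is supported in $S$, and its field satisfies
\begin{equation}\label{eq:BW}
|\p^\alpha B_W| \leq C_\alpha\, b\, w^{-1-|\alpha|}.
\end{equation}
A dilation of ratio $s\geq1$ maps $W$, together with its potential, to a wall with parameters $(sR,sw,b/s)$.

In a meridian plane, the interfaces of \eqref{eq:AW} are circles around the core. They all avoid the two layers
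\[
Z_1 = \{1/8 \leq \tau \leq 3/8\}, \qquad Z_2 = \{5/8 \leq \tau \leq 7/8\},
\]
except possibly for $m=\Phi$. On $Z_1$ the mass is $m/\rho$ and on $Z_2$ it is $(m-\Phi)/\rho$. For each $m$, one of the two is large. We cut each sector in the corresponding layer.

\begin{prop}\label{prop:wall}
Assume that $A=A_W$ on $S$; no assumption is made elsewhere. There is a linear map $P : C^\infty(\R^3) \to C_c^\infty(U)$, with $P\psi=\psi$ near $\overline T$, that has the following property. If $L\psi=E\psi$, and if $E\geq 0$ and $\mu>0$ satisfy $E+4\mu^2 \leq b^2$ and $\mu w \geq 16$, then
\begin{equation}\label{eq:wall}
\|(L-E)P\psi\| \leq C(1+E)^{1/2}\, e^{-\mu w/16}\, \|\psi\|_{L^2(S)}.
\end{equation}
The constant $C$ is universal.
\end{prop}

\begin{proof}
\textbf{1.} Let $J=D_\te$ in the Schr\"odinger case and $J = D_\te+\sigma_3/2$ in the Pauli case. On $S$, the operator $J$ commutes with $L$ and with functions of $(\rho,z)$. So do the orthogonal projections
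\[
Q_1 = \mathbf{1}_{|J| \geq \Phi/2}, \qquad Q_2 = \mathbf{1}_{|J|<\Phi/2}.
\]
They preserve smoothness, since $Q_2$ retains finitely many Fourier modes in $\te$.

On $Z_j$, let $d\in[0,w/8]$ be the distance to $\p Z_j$; this is a function of $t$. Pick a smooth function $\chi_j(\tau)$ that decreases from $1$ to $0$, and whose derivative is supported in $Z_j\cap\{d \geq 3w/32\}$. We can arrange $|\nabla\chi_j|+|\Delta\chi_j| \leq C$. Define
\[
P\psi = \chi_1Q_1\psi + \chi_2Q_2\psi \quad \text{on } S,
\]
and extend it by $\psi$ on $T$ and by $0$ outside $U$. The functions $u_j = Q_j\psi$ solve $Lu_j=Eu_j$ on $S$. Hence
\begin{equation}\label{eq:comm}
(L-E)P\psi = -\sum_{j=1}^2 \big( (\Delta\chi_j)u_j + 2i\,\nabla\chi_j\cdot\Pi u_j\big).
\end{equation}

\textbf{2.} On $Z_j$ the field vanishes, so $L=\Pi^2$. Moreover $A=\Psi_j\,d\te$ there, with $\Psi_1=0$ and $\Psi_2=\Phi$. On the range of $Q_j$ we have
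\[
|D_\te-\Psi_j| \geq (\Phi-1)/2 \geq 7bR/2 \geq b\rho.
\]
Let $f(t)$ be real, Lipschitz and supported in $Z_j$. Keeping only the angular component of $\Pi$, then integrating by parts, we obtain
\begin{equation}\label{eq:agmon}
b^2\|fu_j\|^2 \leq \|\Pi(fu_j)\|^2 = E\|fu_j\|^2 + \big\||\nabla f|u_j\big\|^2.
\end{equation}

\textbf{3.} Take the Agmon weight $f=e^{\mu d}-1$, for which $|\nabla f|=\mu(f+1)$ on $Z_j$. Then \eqref{eq:agmon} gives
\[
4\mu^2\|fu_j\|^2 \leq 2\mu^2\|fu_j\|^2+2\mu^2\|u_j\|_{L^2(S)}^2.
\]
Thus $\|fu_j\| \leq \|\psi\|_{L^2(S)}$. Since $\mu w\geq16$, this yields
\[
\|u_j\|_{L^2(Z_j \cap \{d \geq w/16\})} \leq 2e^{-\mu w/16}\|\psi\|_{L^2(S)}.
\]
Now use the equality in \eqref{eq:agmon} with a cutoff $f$ that is supported in $\{d\geq w/16\}$ and equal to $1$ on $\{d \geq 3w/32\}$. It bounds $\Pi u_j$ on the support of $\nabla\chi_j$ by the right-hand side of \eqref{eq:wall}. Both bounds, inserted in \eqref{eq:comm}, give \eqref{eq:wall}.
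\end{proof}

\section{Localization by nested walls}\label{sec:3}

Fix nondecreasing sequences $R_n$, $w_n$, $b_n$ ($n\geq1$) with
\begin{equation}\label{eq:scales}
R_1 \geq 100, \qquad R_{n+1} \geq 100R_n, \qquad 1 \leq b_n \leq w_n \leq R_n/2,
\end{equation}
and let $b_\infty=\lim b_n$. A wall has \emph{level} $n$ if its parameters are $(R_n,w_n,b_n)$. We index the objects attached to a wall by $W$, and set $K_W=\mathbb{B}(c_W,5R_W)$.

A \emph{system} is a family of walls, each with a level, such that:
\begin{itemize}
\item the balls $K_W$ of any given level are pairwise disjoint;
\item $K_W$ does not meet the shell of any wall of higher level.
\end{itemize}
We write $W \prec W'$ when $K_W \subset T_{W'}$. This relation is transitive and raises the level. If $W'$ has higher level than $W$, then $K_W$ is connected and avoids $S_{W'}$. Therefore
\begin{equation}\label{eq:dich}
\text{either } W \prec W', \qquad \text{or } K_W \cap \overline{U_{W'}} = \emptyset.
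\end{equation}
In particular, the walls $W'$ with $W\prec W'$ are totally ordered.

A \emph{chain} in a system is a sequence of walls $W_k$, of levels $n_1<n_2<\dots$, such that the core of $W_k$ passes within $R_{n_k}/2$ of the origin and
\begin{equation}\label{eq:chain}
\log R_{n_{k+2}} = o(w_{n_k}), \qquad k\to\infty.
\end{equation}
The origin lies in $K_{W_k}\cap T_{W_{k+1}}$, so $W_k\prec W_{k+1}$ by \eqref{eq:dich}.

To rule out resonances, we slightly dilate each wall together with everything that it encloses. Given parameters $s_W \in [1,1+R_W^{-2}]$, let $\Delta_W(x) = c_W+s_W(x-c_W)$ and
\begin{equation}\label{eq:G}
G_W = \cdots \circ \Delta_{W''} \circ \Delta_{W'} \circ \Delta_W,
\end{equation}
where $W' \prec W'' \prec \cdots$ is the list of all walls above $W$. Lemma \ref{lem:geo} shows that this composition converges. Let $W^s=G_W(W)$ be the moved wall, and
\begin{equation}\label{eq:A}
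A = \sum_W A_{W^s}.
\end{equation}

\begin{theo}\label{thm:3}
Consider a system that contains a chain. Let the $s_W$ be independent, and uniformly distributed in $[1,1+R_W^{-2}]$. Then almost surely, for the potential \eqref{eq:A}:
\begin{itemize}
\item $L$ has spectrum $[0,\infty)$, which is pure point in $[0,b_\infty^2)$;
\item $H$ has spectrum $\R$, which is pure point in $(-b_\infty,b_\infty)$.
\end{itemize}
For each eigenfunction with a nonzero eigenvalue in these intervals, there is $c>0$ such that
\begin{equation}\label{eq:tail}
\|\psi\|_{L^2(|x| \geq 7R_{n_k})} \leq e^{-cw_{n_k}} \qquad \text{for $k$ large.}
\end{equation}
\end{theo}

\subsection{Structure of the proof of Theorem \ref{thm:3}}
The argument has three parts.
\begin{enumerate}
\item Varying $s_W$ rescales the spectrum inside $W$, and has no effect beyond the next wall; see \S\ref{sec:3.2}.
\item Consequently, the region enclosed by $W_k$ does not resonate with the region between $W_{k+1}$ and $W_{k+2}$; see \S\ref{sec:3.3}.
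\item By Proposition \ref{prop:wall}, a generalized eigenfunction resonates with the first region. It must then be small in the second; see \S\ref{sec:3.4}.
\end{enumerate}

\subsection{Geometry of the dilations}\label{sec:3.2}

\begin{lemm}\label{lem:geo}
For every choice of the parameters:
\begin{itemize}
\item[(a)] $G_W$ is a dilation of ratio in $[1,1+2R_W^{-2}]$, and it moves the points of $\mathbb{B}(c_W,4R_W)$ by at most $1$.
\item[(b)] The moved shells are at mutual distance at least $100$. If $W\prec W'$, then $\overline{U_{W^s}} \subset T_{W'^s}$.
\item[(c)] Fix $W$ and all parameters other than $s_W$. Only $W$ and the walls below it move when $s_W$ varies. The set $U_{W^s}$, together with the restriction of $A$ to it, is the image of its value at $s_W=1$ under a dilation of ratio $s_W$.
\end{itemize}
\end{lemm}

\begin{proof}
\textbf{1.} The ratios in \eqref{eq:G} have product at most $1+2R_W^{-2}$, by \eqref{eq:scales}. Follow a point of $\mathbb{B}(c_W,4R_W)$ through the composition. As long as it has moved by at most $1$, it stays in $K_W$, hence in $\mathbb{B}(c_{W'},4R_{W'})$ for every $W'\succ W$. The factor $\Delta_{W'}$ then moves it by at most $4/R_{W'}$, and likewise for $\Delta_W$. Since $\sum_n 4/R_n<1$, induction gives convergence and (a).

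\textbf{2.} The set $\overline{U_W}$ is at distance at least $3R_W/2 \geq 150$ from the complement of $K_W$. So the unmoved shells are at mutual distance at least $150$, and if $W \prec W'$ then $\overline{U_W}$ is at distance at least $150$ from the complement of $T_{W'}$. Together with (a), this gives (b).

\textbf{3.} Write $G_W = G\circ\Delta_W$, where $G$ does not depend on $s_W$. If $W' \prec W$, then $G_{W'} = G\circ\Delta_W\circ G'$, where $G'$ does not depend on $s_W$ either. Hence $W$ and all walls below it are obtained from their positions at $s_W=1$ by the same map $G\circ\Delta_W\circ G^{-1}$, a dilation of ratio $s_W$.

For any other wall $W'$, the map $G_{W'}$ does not involve $s_W$. By \eqref{eq:dich} and the definition of a system, $S_{W'}$ is at distance at least $150$ from $U_W$. By (a), the moved shell of $W'$ does not meet $U_{W^s}$. This proves (c).
\end{proof}

By (b), the sum \eqref{eq:A} is locally finite, and $A=A_{W^s}$ on the shell of $W^s$. By \eqref{eq:BW},
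\begin{equation}\label{eq:Bn}
|\p^\alpha B| \leq C_\alpha\, b_n w_n^{-1-|\alpha|} \quad \text{on the moved shells of level $n$,}
\end{equation}
and $B=0$ elsewhere. In particular, $B$ is bounded by a universal constant.

From now on we write $r_k=R_{n_k}$ and $v_k=w_{n_k}$. We denote by $T_k$, $U_k$ the sets attached to the moved wall $W_k^s$, and define
\[
V_k = U_{k+1}\setminus\overline{T_k}.
\]
By Lemma \ref{lem:geo},
\begin{equation}\label{eq:incl}
\mathbb{B}(0,r_k/4) \subset T_k, \qquad \overline{U_k} \subset T_{k+1}\cap\mathbb{B}(0,7r_k).
\end{equation}

\subsection{Absence of double resonances}\label{sec:3.3}

\begin{lemm}\label{lem:res}
Almost surely, for every integer $M\geq1$ and all sufficiently large $k$,
\begin{equation}\label{eq:res}
\dist\Big( \spec(L_{U_k}) \cap [1/M,M],\ \spec(L_{V_{k+1}}) \Big) \geq r_{k+2}^{-9}.
\end{equation}
\end{lemm}

\begin{proof}
\textbf{1.} For $O$ bounded and open, the min-max principle and the diamagnetic inequality give
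\[
\operatorname{Tr} e^{-L_O} \leq 2e^{\|B\|_\infty}(4\pi)^{-3/2}|O|.
\]
Hence $L_O$ has at most $C_M|O|$ eigenvalues in $[0,2M]$.

\textbf{2.} Condition on all parameters except $s=s_{W_k}$. The walls that move with $s$ remain in $T_{k+1}$. So $L_{V_{k+1}}$ does not depend on $s$, and it has at most $C_Mr_{k+2}^3$ eigenvalues $\nu$ in $[0,2M]$.

By Lemma \ref{lem:geo}(c), the eigenvalues of $L_{U_k}$ are the numbers $s^{-2}\lambda$, where $\lambda$ runs over the eigenvalues at $s=1$. Only those with $\lambda\in[1/M,2M]$ can enter $[1/M,M]$, and there are at most $C_Mr_k^3$ of them.

For such $\lambda$, the derivative of $s \mapsto s^{-2}\lambda$ is at most $-1/M$. As $s$ is uniform in an interval of length $r_k^{-2}$, each event $|s^{-2}\lambda-\nu|<r_{k+2}^{-9}$ has probability at most $2Mr_k^2r_{k+2}^{-9}$. Summing over $\lambda$ and $\nu$, we find that \eqref{eq:res} fails with probability at most $C_M r_{k+2}^{-1}$. This is summable in $k$, and the Borel--Cantelli lemma applies.
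\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}\label{sec:3.4}
We use the expansion in generalized eigenfunctions in the following form; see \cite[\S C.5]{Si82} and \cite{PSW89}. If $\lr{x}^{-2}(L+1)^{-1}$ is Hilbert--Schmidt, then for almost every $E$ with respect to the spectral measure of $L$ there is a distributional solution of
\begin{equation}\label{eq:gen}
L\psi = E\psi, \qquad \psi \neq 0, \qquad \lr{x}^{-2}\psi \in L^2(\R^3).
\end{equation}
The hypothesis holds for $\Pi^2$ by the diamagnetic inequality, and for $H^2$ because $B$ is bounded. Solutions of \eqref{eq:gen} are smooth by ellipticity.

\begin{proof}[Proof of Theorem \ref{thm:3}]
Fix parameters for which Lemma \ref{lem:res} holds.

\textbf{1.} Let $\psi$ solve \eqref{eq:gen} with $0<E<b_\infty^2$. Pick $\mu>0$ with $E+4\mu^2<b_\infty^2$. The heights of the walls $W_k^s$ tend to $b_\infty$, and their thicknesses are at least $v_k$. So Proposition \ref{prop:wall} applies to $W_k^s$ for large $k$; we call $P_k$ the corresponding map. By \eqref{eq:incl} and \eqref{eq:chain}, for large $k$,
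\begin{equation}\label{eq:quasi}
\|(L-E)P_k\psi\| \leq Cr_k^2e^{-\mu v_k/16} \leq \eps_k, \qquad \eps_k = e^{-\mu v_k/20}.
\end{equation}

\textbf{2.} We have $P_k\psi\in C_c^\infty(U_k)$, and $\|P_k\psi\| \geq \|\psi\|_{L^2(T_k)}$ is bounded below for large $k$. By \eqref{eq:quasi}, the operator $L_{U_k}$ has an eigenvalue at distance $O(\eps_k)$ from $E$. Now $\eps_k=o(r_{k+2}^{-9})$ by \eqref{eq:chain}. Lemma \ref{lem:res}, with $M$ such that $E\in(1/M,M)$, therefore gives
\begin{equation}\label{eq:far}
\dist\big(E,\spec(L_{V_{k+1}})\big) \geq \tfrac12 r_{k+2}^{-9} \qquad \text{for $k$ large.}
\end{equation}

\textbf{3.} The function $\phi_k = P_{k+1}\psi-P_k\psi$ belongs to $C_c^\infty(V_k)$. We apply \eqref{eq:far} with $k-1$ in place of $k$, and use \eqref{eq:quasi} and \eqref{eq:chain}. For large $k$,
\[
\|\phi_k\| \leq 2r_{k+1}^9(\eps_k+\eps_{k+1}) \leq e^{-\mu v_k/30}.
\]
The sets $T_k$ exhaust $\R^3$, so $\psi = P_k\psi+\sum_{j\geq k}\phi_j$, the sum being locally finite. Since $v_j/j\to\infty$, the series $\sum_j e^{-\mu v_j/120}$ converges. We deduce that
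\[
\|\psi-P_k\psi\| \leq e^{-\mu v_k/40} \qquad \text{for $k$ large.}
\]
Thus $\psi\in L^2$, and \eqref{eq:tail} holds.

\textbf{4.} Step 3 shows that spectrally almost every $E\in(0,b_\infty^2)$ is an eigenvalue of $L$. Eigenvalues form a countable set, and the point $0$ carries no continuous spectral mass. Hence $L$ is pure point in $[0,b_\infty^2)$.

If a vector has a continuous spectral measure for $H$, carried by $(-b_\infty,b_\infty)$, then it has a continuous spectral measure for $H^2$, carried by $[0,b_\infty^2)$. It must therefore vanish. Eigenfunctions of $H$ are eigenfunctions of $H^2$, so they satisfy \eqref{eq:tail}.

Finally, $A$ vanishes on the inner half of the shell of $W_k^s$, which contains a ball of radius $v_k/8\to\infty$. Truncated plane waves in these balls show that $\spec(H)=\R$ and $\spec(L)=[0,\infty)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
Take
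\[
R_n=100^n, \qquad w_n=R_n/2, \qquad b_n=\min\big(b(R_n/2),R_n^{1/2}\big).
\]
Then \eqref{eq:scales} holds, and $b_n$ has the same limit as the function $b$. Let $W_n$ be the wall of level $n$ centered at $(2R_n,0,0)$. Its core passes through the origin, so
\[
K_{W_n} \subset \mathbb{B}(0,7R_n) \subset T_{W_{n'}} \qquad \text{for } n'>n.
\]
These walls form a system, which is itself a chain. Pick any parameters for which Theorem \ref{thm:3} holds for both choices of $L$.

On the shell of $W_n^s$ we have $R_n/2\leq|x|\leq7R_n$, so \eqref{eq:Bn} gives \eqref{eq:decay}. Since $R_{n+1}=200w_n$, the estimate \eqref{eq:tail} gives exponential decay. \qed

\subsection{Proof of Theorem \ref{thm:2}}
\textbf{1.} Take $R_1\geq100$ and
\[
R_{n+1}=R_n^2, \qquad w_n=R_n^{1/2}, \qquad b_n=R_n^{1/4}.
\]
Let $X_n$, $n\geq1$, be independent Poisson processes on $\R^3$ with intensities $R_n^{-3}$. To each $c\in X_n$ we attach the wall $W$ of level $n$ centered at $c$, and an independent parameter $s_W$, uniform in $[1,1+R_n^{-2}]$. We keep this wall if:
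\begin{itemize}
\item[(i)] no other point of $X_n$ lies in $\mathbb{B}(c,10R_n)$;
\item[(ii)] $K_W$ meets no shell attached to a point of $\bigcup_{m>n}X_m$, whether kept or not.
\end{itemize}
The kept walls form a system, and we define $A$ by \eqref{eq:A}.

This construction is measurable and commutes with translations. So $A$ is a factor of a homogeneous marked Poisson process, and is therefore stationary and mixing. By \eqref{eq:Bn}, $\|B\|_{C^N}\leq C_NR_1^{-1/4}$, which is at most $\eps$ if $R_1$ is large.

\textbf{2.} We show that the system almost surely contains a chain. Let $\mathcal{E}_n$ be the event that some $c\in X_n$ satisfies (i) and has its core within $R_n/2$ of the origin. These events are independent. By scaling, they have the same probability $q>0$. Since $\sum_n(1-q)^n<\infty$, almost surely every interval $(n,2n]$ with $n$ large contains an index $m$ for which $\mathcal{E}_m$ occurs.

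Let $\mathcal{F}_n$ be the event that a shell of level $m>n$, kept or not, meets $\mathbb{B}(0,8R_n)$. Since $R_n\leq w_m$, the $8R_n$-neighborhood of such a shell has volume at most $CR_m^2w_m$. Hence
\[
\mathbb{P}(\mathcal{F}_n) \leq C\sum_{m>n}\frac{w_m}{R_m} \leq \frac{C}{R_n},
\]
and almost surely only finitely many $\mathcal{F}_n$ occur.

A wall that realizes $\mathcal{E}_n$ has $K_W\subset\mathbb{B}(0,8R_n)$, so it is kept unless $\mathcal{F}_n$ occurs. We obtain kept walls $W_k$, with cores within $R_{n_k}/2$ of the origin, whose levels satisfy $n_k<n_{k+1}\leq2n_k$. Then
\[
\log R_{n_{k+2}} \leq 2^{4n_k}\log R_1, \qquad w_{n_k}=R_1^{\,2^{n_k-2}},
\]
which gives \eqref{eq:chain}.

\textbf{3.} The system and the chain depend only on the processes $X_n$. We condition on them and apply Theorem \ref{thm:3}, with $b_\infty=\infty$. By \eqref{eq:chain}, $e^{-cw_{n_k}}$ is eventually smaller than any fixed negative power of $R_{n_{k+1}}$. So \eqref{eq:tail} gives the stated decay. \qed

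\begin{rem}
In this example $B$ is bounded but $A$ is not. The same proof with $b_n=1$ gives a stationary and mixing potential $A$ that is itself bounded, and for which $H$ is pure point in $(-1,1)$.
\end{rem}

\section{The effect of a boundary}\label{sec:4}

Let $\Omega\subset\R^3$ be open, and let $A$ be smooth in $\Omega$. We say that $A$ \emph{confines} if $H$ is essentially self-adjoint on $C_c^\infty(\Omega,\C^2)$. The massive Dirac operator is unitarily equivalent to a bounded perturbation of $H\oplus(-H)$, so it is essentially self-adjoint exactly when $H$ is. We write $\delta(x)=\dist(x,\p\Omega)$.

\begin{theo}\label{thm:4}
\begin{itemize}
\item[(a)] Every open set $\Omega\subset\R^3$ carries a smooth vector potential that confines.
\item[(b)] There is a smooth solid torus $\Omega$ with the following property. For every nonincreasing function $\omega:(0,\infty)\to(0,\infty)$, some smooth vector potential on $\Omega$ satisfies $|B|\geq\omega(\delta)$ near $\p\Omega$ and does not confine.
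\end{itemize}
\end{theo}

Part (b) contrasts with the planar criterion of \cite{NNO21}. In part (a), we do not estimate the growth of the field.

\subsection{Proof of Theorem \ref{thm:4}(a)}\label{sec:4.1}
The edge states of \cite{BBD} carry current along their interface and none across it. The next lemma is a version of this fact that needs no symmetry. It comes from the Lorentz force law.

\begin{lemm}\label{lem:cur}
Let $O\subset\R^3$ be an open set with coordinates $(y_1,y_2,t)$, and let $f\in C_c^\infty(O,\R)$. There is $C>0$ such that, if $A=\Lambda\,t\,dy_1$ on $O$ with $\Lambda\geq1$, then for all $\psi\in C^\infty(O,\C^2)$,
\[
\left|\int f\lr{\psi,(\sigma\cdot\nabla t)\psi}dx\right| \leq C\Lambda^{-1/2}\left(\|\psi\|_{L^2(O)}^2+\|H\psi\|_{L^2(O)}^2\right).
\]
\end{lemm}

\begin{proof}
Let $X=f\p_{y_1}$, with Cartesian components $X_k$. We have $[\Pi_j,\Pi_k]=i(\p_jA_k-\p_kA_j)$ and $dA=\Lambda\,dt\wedge dy_1$. Therefore
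\[
[H,X\cdot\Pi] = i\Lambda f\,\sigma\cdot\nabla t+\sum_{j,k}\sigma_j(D_{x_j}X_k)\Pi_k.
\]
Pick $\eta\in C_c^\infty(O)$ equal to $1$ near the support of $f$. We apply this identity to $\psi$, pair it with $\psi$ and integrate by parts. With all norms taken on $O$,
\[
\Lambda\left|\int f\lr{\psi,(\sigma\cdot\nabla t)\psi}dx\right| \leq C\big(\|H\psi\|+\|\psi\|\big)\big(\|\Pi(\eta\psi)\|+\|\psi\|\big).
\]
Since $|B|\leq C\Lambda$ on the support of $\eta$, the identity $H^2=\Pi^2-\sigma\cdot B$ gives
\[
\|\Pi(\eta\psi)\|\leq C\big(\|H\psi\|+\Lambda^{1/2}\|\psi\|\big).
\]
The lemma follows from these two bounds.
\end{proof}

A closed surface need not carry a nonvanishing tangent field. We therefore cover it by many staggered plates, each with its own field.

\begin{lemm}\label{lem:lab}
Let $\Omega'$ be a smooth bounded open set, $\mathcal N$ an open neighborhood of $\p\Omega'$, and $\eps>0$. There exist a smooth potential $A$ with compact support in $\mathcal N$, and $\chi\in C_c^\infty(\Omega'\cup\mathcal N,[0,1])$ equal to $1$ on $\Omega'$, such that for all $\psi\in C^\infty(\mathcal N,\C^2)$,
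\begin{equation}\label{eq:lab}
\left|\int\lr{\psi,(\sigma\cdot\nabla\chi)\psi}dx\right| \leq \eps\left(\|\psi\|_{L^2(\mathcal N)}^2+\|H\psi\|_{L^2(\mathcal N)}^2\right).
\end{equation}
\end{lemm}

\begin{proof}
\textbf{1.} Use normal coordinates $(y,t)\in\p\Omega'\times[0,t_0]$ on an exterior collar contained in $\mathcal N$. Let $\varphi_1,\dots,\varphi_M$ be a partition of unity on $\p\Omega'$, subordinate to coordinate charts $Y_1,\dots,Y_M$. Let $K$ bound $\sum_j|\nabla\varphi_j|$ on the collar, and fix an integer $n\geq\max(1,2K/\eps)$.

Split $(0,t_0)$ into $n$ consecutive open intervals $I_i$, and each $I_i$ into $M$ consecutive open intervals $I_{ij}$. Let $\chi_{ij}(t)$ decrease smoothly from $1$ to $0$, with derivative compactly supported in $I_{ij}$. On the collar, set
\[
\chi=\frac1n\sum_{i,j}\varphi_j(y)\chi_{ij}(t).
\]
Extend it by $1$ on $\Omega'$ and by $0$ elsewhere. Then
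\begin{equation}\label{eq:grad}
\nabla\chi=\sum_{i,j}f_{ij}\nabla t+\frac1n\sum_{i,j}\chi_{ij}\nabla\varphi_j, \qquad f_{ij}=\frac1n\varphi_j\chi_{ij}'.
\end{equation}

\textbf{2.} If $t\notin I_i$, then $\chi_{ij}(t)$ does not depend on $j$, and so $\sum_j\chi_{ij}\nabla\varphi_j=0$. At each point, at most one index $i$ contributes to the second sum in \eqref{eq:grad}. That sum is thus bounded by $K/n\leq\eps/2$.

\textbf{3.} The functions $f_{ij}$ are compactly supported in the disjoint open sets $Y_j\times I_{ij}$. Choose open sets $O_{ij}$ with $\operatorname{supp}f_{ij}\subset O_{ij}\Subset Y_j\times I_{ij}$. Choose a smooth $1$-form $A_1$, compactly supported in $\mathcal N$, that equals $t\,dy_1$ on each $O_{ij}$, where $y_1$ is the first coordinate of $Y_j$. Set $A=\Lambda A_1$. By Lemma \ref{lem:cur}, the first sum in \eqref{eq:grad} contributes at most half of the right-hand side of \eqref{eq:lab} once $\Lambda$ is large.
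\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}(a)]
Exhaust $\Omega$ by smooth bounded open sets $\Omega_k\Subset\Omega_{k+1}$. Choose disjoint neighborhoods $\mathcal N_k\Subset\Omega$ of their boundaries that form a locally finite family in $\Omega$. Lemma \ref{lem:lab} with $\eps=1/k$ provides $A_k$ and $\chi_k$. We set $A=\sum_kA_k$.

Let $\psi\in L^2(\Omega,\C^2)$ solve $H\psi=\pm i\psi$. It is smooth by ellipticity. Since $[H,\chi_k]=-i\sigma\cdot\nabla\chi_k$,
\[
2\int\chi_k|\psi|^2dx=\left|\int\lr{\psi,(\sigma\cdot\nabla\chi_k)\psi}dx\right|\leq\frac2k\|\psi\|^2.
\]
Letting $k\to\infty$ gives $\psi=0$. Both deficiency indices vanish.
\end{proof}

\subsection{Proof of Theorem \ref{thm:4}(b)}\label{sec:4.2}
Let $\Sigma\subset\{1<\rho<3,\ z>0\}$ be a smooth bounded convex open set whose boundary contains the segment $\{|\rho-2|\leq1/2,\ z=0\}$. Let $\Omega$ be the solid torus obtained by rotating $\Sigma$ about the vertical axis. Then $\delta$ is the distance to $\p\Sigma$ in a meridian plane, and $\delta=z$ near the point $(\rho,z)=(2,0)$. We send an edge state to the boundary along the interface $\rho=2$.

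\textbf{1.} Choose a smooth function $q$ on $(0,1]$ with $0<q\leq\min(1,\omega^{-1/8})$, and set
\[
\ell(\delta)=\int_0^\delta(\delta-s)q(s)\,ds, \qquad F=\ell^{-8}.
\]
For $\delta\leq1$ we have $\ell\leq\delta^2\omega(\delta)^{-1/8}$, $0\leq\ell',\ell''\leq1$ and $\delta\ell'\geq\ell$. Consequently,
\begin{equation}\label{eq:F}
F\geq\delta^{-16}\omega(\delta), \qquad \frac8\delta\leq\left|\frac{F'}{F}\right|\leq\frac8\ell, \qquad \left|\left(\frac{F'}{F}\right)'\right|\leq\frac{16}{\ell^2}.
\end{equation}
Let $A=\Psi\,d\te$, where $\Psi$ is smooth in $\Sigma$ and
\[
\Psi=\tfrac12+gF(\delta) \ \text{ near } \p\Sigma, \qquad g=\rho(\rho-2).
\]

\textbf{2.} We bound the field from below, using $\nabla\Psi=F\nabla g+gF'\nabla\delta$. The line $\rho=2$ crosses $\p\Sigma$ transversally. So there is $c>0$ such that, at points near $\p\Sigma$ where $|g|\leq c$, the component of $\nabla g$ orthogonal to $\nabla\delta$ has size at least $c$. At these points $|\nabla\Psi|\geq cF$. Where $|g|\geq c$, \eqref{eq:F} gives $|\nabla\Psi|\geq(8c/\delta-C)F$.

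In both cases, $|B|\geq c'F\geq\omega(\delta)$ for $\delta$ small.

\textbf{3.} Put $y=\rho-2$. Near $(y,z)=(0,0)$ we have $\kappa_{1/2}=-F(z)y$, and \eqref{eq:hm} becomes
\[
h_{1/2}=\matrice{D_z & i\aaa^* \\ -i\aaa & -D_z}, \qquad \aaa=\p_y+Fy, \qquad \aaa^*=-\p_y+Fy.
\]
This is a straight interface whose slope $F$ blows up at $z=0$. Following \cite[\S3]{BBD}, we take the normalized transverse zero mode and add its first corrector:
\[
u=\matrice{a_0\\ a_1}, \qquad a_0=F^{1/4}e^{-Fy^2/2}, \qquad a_1=-\frac{F'}{4F}\,y\,a_0.
\]
A computation gives
\[
\aaa a_0=0, \qquad \p_za_0=\frac{F'}{4F}(1-2Fy^2)a_0, \qquad \aaa^*(ya_0)=(2Fy^2-1)a_0.
\]
Hence $D_za_0+i\aaa^*a_1=0$, and $h_{1/2}u=(0,-D_za_1)^\top$. By \eqref{eq:F} and $F^{-1/2}=\ell^4$, the norms in $L^2(dy)$ satisfy
\begin{equation}\label{eq:norms}
\|a_0\|^2=\sqrt\pi, \qquad \|a_1\|\leq C\ell^3, \qquad \|\p_za_1\|\leq C\ell^2.
\end{equation}

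\textbf{4.} Let $\eta(y,z)$ be a smooth cutoff, equal to $1$ near $(0,0)$ and supported in the region where Step 3 applies. Set $v=\eta u$ and $\psi=\UU_{1/2}v$. By \eqref{eq:norms} and Lemma \ref{lem:red}, both $\psi$ and $H\psi$ lie in $L^2(\Omega)$. So $\psi$ belongs to the domain of the adjoint of $H|_{C_c^\infty(\Omega)}$.

We integrate by parts on $\{z>z_0\}$ and let $z_0\to0$. Since $a_0^2$ concentrates at $y=0$, \eqref{eq:norms} gives
\[
\lr{\psi,H\psi}-\lr{H\psi,\psi}=i\lim_{z_0\to0}\int\lr{v,\sigma_3v}(y,z_0)\,dy=i\sqrt\pi.
\]
The adjoint is not symmetric, and therefore $A$ does not confine. \qed

\end{document}
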